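# Reconstructing words below the square-root bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two words are equivalent under Simon's congruence if they have the same scattered subwords of length at most $k$. They are $k$-binomially equivalent if these subwords also occur equally often. The $k$-deck problem, posed in 1973, asks for the least $k$ at which $k$-binomial equivalence becomes equality on words of length $n$. The best known upper bound has been $O(\sqrt n)$ since 1997.

We prove the bound $O(n^{0.4999})$. More precisely, for all sufficiently large $k$, two distinct $k$-binomially equivalent words have length greater than $k^{2.0005}$. The main tool is a dimension argument which expresses occurrences of contiguous factors as quotients of subword counts with a common denominator.

## 1 Introduction

A word $v$ is a (scattered) *subword* of $x$ if it arises from $x$ by deleting letters. The *binomial coefficient* $\binom{x}{v}$ is the number of sets of positions of $x$ which spell $v$. Simon's congruence $x\sim_k y$ requires $x$ and $y$ to have the same subwords of length at most $k$; it underlies the theory of piecewise testable languages [19]. Its counting version is *$k$-binomial equivalence* [16]: we write $x\equiv_k y$ if $\binom xv=\binom yv$ whenever $|v|\le k$.

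Both relations can be tested efficiently. Fleischer and Kufleitner [7] test $\sim_k$ in time $O(|A|n)$ for words of length $n$ over an alphabet $A$, and Gawrychowski et al. [10] find the largest $k$ with $x\sim_k y$ in linear time. Freydenberger et al. [9] test $\equiv_k$ in polynomial time. A more basic question is how much information the relations retain: from which $k$ on is every class a singleton? For Simon's congruence on words of length $n$, a theorem of Schützenberger and Simon gives the answer $\lfloor n/2\rfloor+1$; see [13, Chapter 6].

For $\equiv_k$, this is the *$k$-deck problem* of Kalashnik [11]. Let $\theta(n)$ be the least $k$ such that no two distinct words of length $n$ are $k$-binomially equivalent. Manvel et al. [14] gave a logarithmic lower bound and a linear upper bound. Scott [18] proved $\theta(n)=O(\sqrt{n\log n})$, and Krasikov and Roditty [12] proved $\theta(n)=O(\sqrt n)$. Foster and Krasikov [8] improved the constant. The best lower bound is $\exp(\Omega(\sqrt{\log n}))$, due to Dudík and Schulman [5]. Recent papers still report these bounds as the state of the art [1, 15].

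The square-root bound comes from comparing the power sums of the positions of one letter. This leads to the order of vanishing at $1$ of polynomials with coefficients in $\{-1,0,1\}$, studied by Borwein, Erdélyi and Kós [2]. By the pigeonhole principle, that approach cannot lower the exponent $1/2$. For separating words by automata, Robson [17] and Chase [3] passed a similar barrier by using the well-separated occurrences of a long factor. Subword counts, however, do not directly reveal where a factor occurs.

We obtain enough access to factors to prove
$$\theta(n)=O(n^{0.4999}).$$
To our knowledge, this is the first improvement on the exponent $1/2$ for arbitrary words. The saving is small and has not been optimized. The idea of thinning out positions by means of factors comes from [3, 17], and the Chebyshev estimate in Section 5 follows the method of [2, 12]. An outline of the proof is given in Section 3.

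## 2 Preliminaries

Letter-to-letter morphisms preserve $\equiv_k$, and two distinct words remain distinct under some such morphism to a binary alphabet. We therefore let $A=\{a,b\}$. A nonempty word is *primitive* if it is not a proper power. We use three standard facts [13]. Commuting words are powers of a common word. A primitive word $u$ occurs in $uu$ only as a prefix and as a suffix. Every period of a word $v$ which is at most $|v|/2$ is a multiple of the least period (Fine and Wilf). We also use the known bound.

**Theorem 1** (Krasikov and Roditty [12])**.** *If $x\ne y$ and $x\equiv_k y$, then $|x|=\Omega(k^2)$.*

Let $F$ be the free group over $A$. The *Magnus morphism* $\mathcal M$, given by $a\mapsto 1+a$ and $b\mapsto 1+b$, maps $F$ to the invertible noncommutative power series. The coefficient of $v$ in $\mathcal M(x)$ is $\binom xv$, which extends binomial coefficients to $x\in F$. In particular, $\equiv_k$ is a cancellative congruence.

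A *statistic of degree at most $j$* is a real linear combination of the functions $\binom{\cdot}{v}$ on $F$ with $|v|\le j$. These form a space $\mathcal S_j$. The statistic $t=\binom\cdot a+\binom\cdot b$ is the *time*; on words it is the length. Statistics have the following properties.

* **(S1)** $\mathcal S_i\mathcal S_j\subseteq\mathcal S_{i+j}$.
* **(S2)** For $f\in\mathcal S_j$ and $u\in F$, we have $\Delta_uf:=f(\cdot\,u)-f\in\mathcal S_{j-1}$. Hence $f(\gamma u^l)=\sum_r\binom lr\Delta_u^rf(\gamma)$ is a polynomial of degree at most $j$ in $l$.
* **(S3)** For $f\in\mathcal S_j$, the function $f(\gamma^{-1}\gamma')$ is a sum of products $f_1(\gamma)f_2(\gamma')$ with $f_1,f_2\in\mathcal S_j$.
* **(S4)** There is a linear map $J$ with $J\mathcal S_j\subseteq\mathcal S_{j+1}$ and $\Delta_aJf=\Delta_bJf=f$, such that for every nonempty word $x$, the value $Jf(x)$ is the sum of $f$ over the nonempty proper prefixes of $x$.

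Property (S1) follows from the infiltration formula of Chen, Fox and Lyndon [4]. Properties (S2) and (S3) follow from (S1) and the multiplicativity of $\mathcal M$. For (S4), map $f=\binom\cdot v$ to $\binom\cdot{va}+\binom\cdot{vb}-f(1)$.

Let $u$ be a nonempty word. The *line* through $\gamma\in F$ is $\{\gamma u^l\mid l\in\mathbb Z\}$. A statistic is *$u$-invariant* if it is constant on all lines. For $f\in\mathcal S_j$, let $f^u(\gamma)$ be the value of the polynomial $l\mapsto f(\gamma u^l)$ at $l=-t(\gamma)/|u|$. By (S1) and (S2), $f^u$ is a $u$-invariant statistic in $\mathcal S_j$. It agrees with $f$ on every line on which $f$ is constant. Newton's formula gives
$$f=\sum_{r\le j}\binom{t/|u|}{r}(\Delta_u^rf)^u. \tag{1}$$

A *generic* element of a real vector space is one avoiding finitely many given proper subspaces. For instance, a generic element of a space of functions on a finite set vanishes only at their common zeros. For spaces of functions $U$ and $M$, we write $UM$ for the span of all products.

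**Lemma 2.** *Let $u$ be primitive, $j\ge1$, and $X\subseteq F$ finite. There is a $u$-invariant $\tau\in\mathcal S_j$ with the following property. If $v$ is a word, $p,pv\in X$, and $\tau(p)=\tau(pv)$, then $v$ is a power of $u$ or $|uv|=\Omega(j^2)$.*

*Proof.* Choose $\tau$ generic. Then $\tau(p)=\tau(pv)$ implies $f^u(p)=f^u(pv)$ for all $f\in\mathcal S_j$. This says that
$$\mathcal M(p)\mathcal M(u)^{-t(p)/|u|}=\mathcal M(pv)\mathcal M(u)^{-t(pv)/|u|}$$
up to degree $j$. So $\mathcal M(v)$ is a real power of $\mathcal M(u)$ up to degree $j$, and $uv\equiv_jvu$. If $uv=vu$, then $v$ is a power of $u$. Otherwise Theorem 1 applies. ∎

## 3 Selections and outline of the paper

Let $\ell(k)$ be the least length of two distinct $k$-binomially equivalent words, and let $\varepsilon=0.0005$. Until the end of Section 7 we assume, for contradiction, that $\ell(k)\le k^{2+\varepsilon}$ for infinitely many $k$. The prefix of length $t$ of a word $x$ is denoted by $x_t$.

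**Lemma 3.** *For arbitrarily large $K$, there are distinct words $x\equiv_Ky$ of length $n\le K^{2+\varepsilon}$ such that $x_t\not\equiv_{\lceil0.8K\rceil}y_t$ for all $0<t<n$.*

*Proof.* Let $\ell(K_1)\le K_1^{2+\varepsilon}$, and let $K\le K_1$ minimize $\ell(K)/K^3$. Then $1\le\ell(K)\le K^3K_1^{\varepsilon-1}\le K^{2+\varepsilon}$, and $K$ tends to infinity with $K_1$. Take distinct $x\equiv_Ky$ of length $n=\ell(K)$.

For $k=\lceil0.8K\rceil$ we have $\ell(k)\ge0.8^3n>n/2$. If $x_t\equiv_ky_t$, then the remaining suffixes are $k$-binomially equivalent too. One of the two pairs has length at most $n/2$, so it consists of equal words. Cancelling it from $x\equiv_Ky$ contradicts $n=\ell(K)$. ∎

We fix such $x,y$ and let $N=K^{2+\varepsilon}$. Asymptotic notation refers to $K\to\infty$, and we omit rounding.

A *point* is a nonempty proper prefix of $x$ or of $y$; points of $x$ and points of $y$ are regarded as distinct. A point $p$ is *followed by* $v$ if $pv$ is a prefix of the same word. By (S4),
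$$\Lambda(f):=\sum_{0<t<n}\bigl(f(x_t)-f(y_t)\bigr)=Jf(x)-Jf(y)=0\qquad\text{for all }f\in\mathcal S_{K-1}. \tag{2}$$

A nonempty set $Y$ of points is a *selection of cost $d$* if some $h\in\mathcal S_d$ is positive on $Y$ and zero at all other points. We call $h$ its *weight*. If $f\in\mathcal S_j$ does not vanish identically on $Y$, then $hf^2$ defines a selection of cost $d+2j$ inside $Y$. We call this *refining $Y$ by $f$*.

**Example 1.** On the prefixes of $abab\cdots ab$, the statistic $\binom\cdot a-\binom\cdot b$ selects the prefixes of odd length at cost $1$. A polynomial in $t$ would need degree about $n/2$.

The next lemma gives two ways of reaching a contradiction. Its second part uses a sign-change argument of the kind applied in [1] to words with few runs.

**Lemma 4.** *Let $Y$ be a selection of cost $o(K)$ with weight $h$.*

1. *$Y$ meets both words, and its points have more than $K/20$ different times.*
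2. *For some time $t$ of a point of $Y$, we have $h(x_t)\ne h(y_t)$ or $x_t\not\equiv_{K^{0.6}}y_t$.*

*Proof.* Since $\Lambda(h)=0$, the set $Y$ meets both words. If it has at most $K/20$ times, refine it by a polynomial in $t$ to a single time $t$. The new weight $h'$ has degree at most $K/10+o(K)$. By (2), $h'(x_t)f(x_t)=h'(y_t)f(y_t)$ for all $f\in\mathcal S_{\lceil0.8K\rceil}$. Taking $f=1$ gives $h'(x_t)=h'(y_t)>0$, and the other $f$ then contradict Lemma 3.

Suppose that the second claim fails. Choose $f$ of least degree such that $\delta(t)=f(x_t)-f(y_t)$ is nonzero at some time of $Y$. This degree is at most $\lceil0.8K\rceil$.

Consider consecutive times $t<t'$ of $Y$. The factors of $x$ and $y$ between them are $K^{0.6}$-binomially equivalent. Unless $t'-t=\Omega(K^{1.2})$, they are the same word $v$. In that case $\delta(t')=\delta(t)$, since $\Delta_vf$ has smaller degree than $f$. So $\delta$ changes only $O(N/K^{1.2})=o(K)$ times along $Y$. Hence some polynomial $r(t)$ of degree $o(K)$ has the sign of $\delta$ at all times of $Y$ where $\delta\ne0$. Then $\Lambda(hrf)>0$, contradicting (2). ∎

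The proof proceeds in three phases.

* **Phase 1:** Find a selection whose points are all followed by the same long factor. Its points form few periodic runs.
* **Phase 2:** Refine it until at most one point of each run is left.
* **Phase 3:** Show that such a sparse selection cannot exist, by studying the gaps between its points.

The **outline** of the paper is as follows. Section 4 develops common denominators and carries out Phase 1. Section 5 contains the analytic argument. The gain over the square root arises there: we use the *lengths* of disjoint intervals as a variable, and most of these lengths are far smaller than $n$. Sections 6 and 7 carry out Phases 2 and 3.

## 4 Common denominators

We start with a variant of the maximal-rank argument of Flanders [6].

**Lemma 5.** *Let $U,M,B$ be spaces of real functions on a finite set with $\dim\,(UM+B)/B\le\kappa$. Then $U$ has a subspace $U_0$ of codimension at most $\kappa$ such that $w^2M\subseteq UB$ for all $w\in U_0$.*

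*Proof.* For $f\in M$, let $\varphi_f\colon U\to(UM+B)/B$ be multiplication by $f$. Choose $f_0$ such that $\varphi_{f_0}$ has maximal rank, and let $U_0$ be its kernel. Let $w\in U_0$ and $f\in M$. Then $\varphi_f(w)$ lies in the image of $\varphi_{f_0}$, since otherwise $\varphi_{f_0+\eta f}$ would have larger rank for small $\eta\ne0$. So $wf=w'f_0+f'$ with $w'\in U$ and $f'\in B$. Hence $w^2f=w'(wf_0)+wf'\in UB$. ∎

A *filtered algebra* on a finite set is an increasing sequence of spaces $B_j$ of real functions with $1\in B_0$ and $B_iB_j\subseteq B_{i+j}$. The next lemma says that a slightly larger module consists of fractions with a common denominator.

**Lemma 6.** *Let $(B_j)$ be a filtered algebra. Let $(M_j)$ be an increasing sequence of spaces such that, for all indices,*
$$B_j\subseteq M_j,\qquad B_lM_j\subseteq M_{l+j},\qquad\dim M_j\le\dim B_{j+d}+d.$$
*For $d\le i\le k\le K$, there is $w\in B_{2i}$ such that $wM_j\subseteq B_{8j}$ for $i\le j\le k$, and such that the zero set $E$ of $w$ satisfies*
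$$\dim B_i|_E\le\frac{2d}{i}\dim B_{8k}+O(d\log K). \tag{3}$$

*Proof.* Consider $j\in\{i,2i,4i,\dots\}$ with $j<2k$. By the pigeonhole principle, some $j'\in[2j,3j]$ satisfies $\dim B_{j'+d}-\dim B_{j'}\le(d/j)\dim B_{8k}$. Since $B_iM_j\subseteq M_{j'}$, Lemma 5 applies to $B_i,M_j,B_{j'}$ with $\kappa=(d/j)\dim B_{8k}+d$. It yields a subspace of $B_i$ whose elements $w_0$ satisfy $w_0^2M_j\subseteq B_{4j}$.

The intersection of these subspaces has codimension at most the right-hand side of (3). Let $w$ be the square of a generic element of the intersection. The whole intersection vanishes on $E$, which gives (3). For arbitrary $j\in[i,k]$, round up to the next of the values $i,2i,4i,\dots$. ∎

**Remark 1.** We will iterate (3). Suppose that all dimensions are at most $2N$, and that $\dim B_j\le K^{-\varepsilon}\dim B_{8j}+D$ for $j=8^lj_0$ with $0\le l\le3/\varepsilon$. Then $\dim B_{j_0}\le2D+1$. All degrees involved are $O(j_0)$.

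Selections are complements of zero sets. A zero set of large dimension nevertheless contains a selection.

**Lemma 7.** *Let $Y$ be a selection of cost $d$, let $C$ be the zero set in $Y$ of some $f\in\mathcal S_j$, and let $k\ge j\ge1$. If $\dim\mathcal S_k|_C>j|Y|/k$, then $C$ contains a selection of cost $d+4k$.*

*Proof.* Write $R_l=\mathcal S_l|_Y$. Some $l\in[k,2k]$ satisfies $\dim R_{l+j}-\dim R_l\le j|Y|/k$. Then
$$\dim R_l|_{Y\setminus C}=\dim fR_l\le\dim R_{l+j}-\dim R_{l+j}|_C<\dim R_l.$$
So some nonzero element of $R_l$ vanishes outside $C$. Refine $Y$ by it. ∎

We can now carry out Phase 1.

**Proposition 8.** *There is a selection of cost $K^{0.8}$ whose points are all followed by the same word of length $L=K^{0.79}$.*

*Proof.* Let $Z$ be the set of points with $t\le n-L$, and let $\sigma$ extend such a point by the next $L$ letters. On $Z$, consider
$$R_j=\mathcal S_j|_Z,\qquad M_j=\{f\circ\sigma\mid f\in\mathcal S_j\},\qquad B_j=R_j\cap M_j.$$
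For $f\in\mathcal S_j$, property (S4) gives $(J^Lf)\circ\sigma=\sum_l\binom LlJ^{L-l}f$ on $Z$. So this function lies in $B_{j+L}$. Its $L$-th differences along the two words are the values of $f$ at the times $L<t\le n-L$. Hence $\dim M_j\le\dim B_{j+L}+2L$, and Lemma 6 applies with $d=2L$.

Apply it with $i=k=j$ for the values $j=8^lK^{0.795}$ of Remark 1. If $w=0$ each time, then $\dim B_{K^{0.795}}=O(L\log K)$. This is false, since $B_j$ contains all polynomials in $t$ of degree at most $j$. So for some $j=\Theta(K^{0.795})$ there is a nonzero $w\in R_{2j}$ with $wM_j\subseteq R_{8j}$.

Let $v$ be the word of length $L$ following some point at which $w\ne0$. By (S3), the function $p\mapsto w(p)\binom{p^{-1}\sigma(p)}{v}$ lies in $R_{9j}$. It is nonzero, and it is supported on points followed by $v$. Multiply a statistic representing it by $\prod_{n-L<l\le n}(t-l)$, and take the square as the weight. ∎

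## 5 Matching intervals

The first lemma says that an integer function with many vanishing moments has a crowded upper end. We allow an unknown real polynomial as a weight.

**Lemma 9.** *Let $\mu\colon\mathbb Z\to\mathbb Z$ have support $z_1>\dots>z_S$ in $[0,K^{O(1)}]$, and let $|\mu|\le K^{O(H)}$. Let $Q$ be a polynomial of degree at most $H$ with $Q\mu\ne0$. Suppose that $\sum_z\mu(z)Q(z)r(z)=0$ for all polynomials $r$ of degree at most $k$. Then $S>k$, and for $H<l\le k/\log^2K$ we have*
$$\frac{z_{H+1}-z_{l+1}}{z_{l+1}}=O\Bigl(\frac{l^2\log^2K}{k^2}\Bigr).$$

*Proof.* Interpolation shows $S>k$. Let $z^*$ maximize $|Q|$ among $z_1,\dots,z_{H+1}$. By Lagrange's formula, $|Q|\le K^{O(H)}|Q(z^*)|$ on the support of $\mu$.

Let $T$ be the Chebyshev polynomial of degree $\lfloor k/2\rfloor$ for the interval $[0,z_{l+1}]$. Let $r$ be the product of $T$ and all $z-z_j$ with $j\le l$ and $z_j\ne z^*$. In the vanishing sum, the term at $z^*$ has absolute value at least $|Q(z^*)|\,T(z_{H+1})$. All other terms together contribute at most $|Q(z^*)|K^{O(l)}$. If $\eta$ denotes the quotient in the statement, we obtain
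$$\tfrac12(1+2\sqrt\eta)^{\lfloor k/2\rfloor}\le T(z_{H+1})\le K^{O(l)}.$$
The claim follows by taking logarithms. ∎

The following setting will occur twice. Let $Z$ be a nonempty finite set, partitioned into $Z_x$ and $Z_y$, and put $\lambda(f)=\sum_{Z_x}f-\sum_{Z_y}f$. Let $(R_j)$ be a filtered algebra on $Z$. Every element of $Z$ has an integer *start* $s$ and *end* $e$ with $0\le s<e\le2N$. We put
$$c=s+e,\qquad g=e-s.$$
Let $A_j$ be spanned by the products of an element of $R_j$ and a polynomial of degree at most $j$ in $c$ and $g^2$. For a given $i$, an element of $Z_x$ and an element of $Z_y$ are *twins* if they agree in $s$, in $e$, and in all functions of $R_i$.

**Proposition 10.** *Let $K^{0.9}\le i\le k\le K$ and $m=N/k^2$, with $im^2=O(kK^{-\varepsilon})$. Assume the following.*

* **(M1)** *The intervals $[s,c/2)$ are pairwise disjoint within $Z_x$ and within $Z_y$.*
* **(M2)** *$R_i$ is spanned by integer-valued functions bounded by $K^{O(i)}$.*
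* **(M3)** *$\dim A_k=O(N/k)$.*
* **(M4)** *Some $\omega\in A_i$ without zeros satisfies $\lambda(g\omega f)=0$ for all $f\in A_k$.*

*Then there is a polynomial $\pi$ in $c$ and $g^2$, of degree at most $k$ and with nonempty support in $Z$, such that either $g\le k$ on its support or every element of its support has a twin.*

*Proof.* *Replacing the weight.* Let $\xi$ be $c$ or $g^2$. We claim that some nonzero polynomial $Q$ of degree $O(im)$ satisfies
$$\lambda\bigl(g\,Q(\xi)f\bigr)=0\qquad\text{for all }f\in A_{k/4}. \tag{4}$$
By (M3), some $j\in[k/2,3k/4]$ satisfies $\dim A_j-\dim A_{j-i}\le\kappa=O(im)$. So $\omega A_{j-i}$ has codimension at most $\kappa$ in $A_j$. If $1,\xi,\dots,\xi^\kappa$ are linearly dependent on $Z$, then (4) is trivial. Otherwise, apply Lemma 5 to their span, $A_{k/4}$, and $\omega A_{j-i}$. This gives $Q\ne0$ of degree at most $2\kappa$ with $Q(\xi)A_{k/4}\subseteq\omega A_{0.9k}$, and (M4) yields (4). Fix a bound $H=O(im)$ on the degree of $Q$, with $H\ge i$.

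*Comparing lengths.* Take $\xi=g^2$. Let $f$ be one of the generators in (M2) times a power $c^j$ with $j\le H$. Put $\mu(z)=\lambda(gf\,\mathbf 1_{g^2=z})$, and suppose that $Q\mu\ne0$. By (4), Lemma 9 applies with $k/8$ in place of $k$.

Write $z_l=g_l^2$. By (M1) we have $\sum_Zg\le8N$, so $g_l\le8N/l$. Lemma 9 with $l=k/(8\log^2K)$ gives $z_{H+1}\le2z_{l+1}$, and hence $g_{H+1}=O(N\log^2K/k)$. The $g_l$ are distinct integers, so Lemma 9 with $l=2H$ gives $H/g_{H+1}=O(H^2\log^2K/k^2)$. Together,
$$Hm=\Omega(k/\log^4K). \tag{5}$$
This contradicts $im^2=O(kK^{-\varepsilon})$. Therefore $Q\mu=0$ for every choice of $f$.

A *level* is a nonempty set of all elements with a given value of $g$. Within a level, $c$ is injective on each of $Z_x$ and $Z_y$. Consider a level with $Q(g^2)\ne0$ and at most $H$ elements. Polynomials of degree at most $H$ isolate each value of $c$ on it, so $Q\mu=0$ shows that all its elements have twins.

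Call all other levels *exceptional*. Since $\sum_Zg\le8N$, at most $4\sqrt{N/H}\le H$ levels have more than $H$ elements. So at most $2H$ levels are exceptional. If some level is not exceptional, let $\pi$ be a polynomial in $g^2$ vanishing exactly on the exceptional ones.

*A single length.* Otherwise, some polynomial $\pi_1(g^2)$ of degree at most $2H$ is the indicator function of a single level $Z'$. If $g\le k$ on $Z'$, take $\pi=\pi_1$. So let $g>k$ on $Z'$. Multiplying by $\pi_1$ shows that (M4) holds on $Z'$ for all $f\in A_{0.9k}$. Hence (4) holds on $Z'$ with $\xi=c$ and a new polynomial $Q$.

For a generator $f$ of $R_i$, put $\mu(z)=\lambda(\pi_1f\,\mathbf 1_{c=z})$. By (M1), the values of $c$ on either side of $Z'$ are at least $k$ apart. If $Q\mu\ne0$, then Lemma 9 with $l=2H$ gives $Hk/N=O(H^2\log^2K/k^2)$, which again implies (5). So every element of $Z'$ with $Q(c)\ne0$ has a twin. If there is such an element, take $\pi=\pi_1Q(c)$.

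If there is none, then $c$ takes at most $H$ values on $Z'$. Choose $\pi$ of degree at most $3H$ supported on one of them. Its support has at most one element on each side. By (M4), $\lambda(g\omega\pi f)=0$ for all $f\in R_i$, so the support is a pair of twins. ∎

## 6 Runs

Let $u$ be a primitive word of length $P\le K$. A selection $Y$ is *$u$-spaced* if all its points are followed by $u$, and any two of them in the same word have distance at least $P$. Two points of $Y$ in the same word belong to the same *run* if the factor between them is a power of $u$. Since $u$ is primitive, each run consists of consecutive points of $Y$.

Let $h$ be the weight of $Y$ and let $Z$ be the set of runs. For a statistic $f$ and $\zeta\in Z$, put
$$If(\zeta)=\sum_{p\in\zeta}h(p)f(p).$$
We need two observations.

* **(R1)** On any $l$ runs of one word, the functions $Ir$, for polynomials $r(t)$ of degree less than $l$, take arbitrary values. Indeed, $Ir(\zeta)=0$ forces a root of $r$ in the time span of $\zeta$. So the linear map in question is injective, and hence bijective.
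* **(R2)** Take $\tau\in\mathcal S_j$ from Lemma 2, where $K^{0.8}\le j\le K$, and put $Tf=\tau J(hf)-J(h\tau f)$. At every point of a run $\zeta$, this statistic has the value
$$\sum_{\zeta'\text{ before }\zeta}\bigl(\tau(\zeta)-\tau(\zeta')\bigr)If(\zeta').$$
This is a triangular linear map applied to $If$, separately in each word. Consecutive runs with the same value of $\tau$ are $\Omega(j^2)$ apart. So the kernel of this map has dimension $O(N/j^2)$.

For functions on $\mathbb Z$, let $\nabla\varphi(z)=\varphi(z)-\varphi(z-P)$.

**Lemma 11.** *A $u$-spaced selection of cost $d=K^{1-4\varepsilon}$ has more than $K^{1-\varepsilon}$ runs.*

*Proof.* Suppose not, and use (R2) with $j=K^{1-\varepsilon}$. By (R1), the statistics $Tr$ with $\deg r<K^{1-\varepsilon}$ give a space of codimension $O(K^{3\varepsilon})$ among the functions on the runs of $x$. Hence we can refine $Y$ by a statistic which is constant on runs, so that only $O(K^{3\varepsilon})$ runs of $x$ remain. Repeat this for $y$. The resulting weight $h'$ has degree $o(K)$ and is supported on $O(K^{3\varepsilon})$ runs. On each of them it is a constant multiple of $h$.

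For $f\in\mathcal S_d$, put $\varphi(t)=(h'f)(x_t)-(h'f)(y_t)$ for $0<t<n$, and extend $\varphi$ by zero. By (S2), each run contributes a polynomial of degree at most $2d$ on a finite progression with difference $P$. So $\nabla^{2d+1}\varphi$ has $O(dK^{3\varepsilon})=o(K)$ nonzero values. By (2), it is orthogonal to all polynomials of degree at most $K/2$. It therefore vanishes, and so does the finitely supported function $\varphi$. This holds for all $f\in\mathcal S_d$, which contradicts Lemma 4(2). ∎

To pick one point per run, we need access to the ends of the runs. We recover them from the moments $I(t^j)$.

**Proposition 12.** *Every $u$-spaced selection $Y$ of cost $d=K^{0.8}$ contains a selection of cost $K^{0.99}$ with at most one point in each run of $Y$.*

*Proof.* Suppose not. Put $k=K^{0.989}$ and $i=K^{0.92}$. Then
$$dN/k=o(i^2),\qquad i(N/k^2)^2=K^{0.965}\le kK^{-\varepsilon}. \tag{6}$$
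Let $R_j$ be the space of functions on $Z$ induced by the $u$-invariant statistics in $\mathcal S_j$.

*Step 1: Dimensions.* Let $\hat Y$ consist of all points $pu^l$, with $p\in Y$, from the first to the last point of the run of $p$. We claim that every $f\in\mathcal S_{k\log K}$ which vanishes on $\hat Y$ vanishes on all lines through $Y$.

Otherwise, choose $l\ge1$ minimal such that $f(pu^l)\ne0$ for some $p\in Y$. Every such $p$ is the last point of its run. Indeed, a later point $pu^j$ with $j\ge l$ would give $pu^l\in\hat Y$, and one with $j<l$ would contradict minimality. Refining $Y$ by $f(\cdot\,u^l)$ therefore contradicts our assumption. This proves the claim.

For $j\le\frac12k\log K$, the claim shows that the polynomials in $t$ of degree at most $j$ with coefficients in $R_j$ restrict injectively to $\hat Y$. Since $|\hat Y|\le2N$, we get
$$\dim R_j=O(N/k)\qquad\text{for }j\le\tfrac12k\log K. \tag{7}$$

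For a nonempty proper prefix $u'$ of $u$, the statistic $h(\cdot\,u')$ vanishes on $\hat Y$, and hence on the lines through $Y$. On these lines we thus have $\Delta_uJ(hf)=hf$ and $\Delta_uTf=0$. So $Tf$ agrees with $(Tf)^u$ on $Y$. Taking $\tau\in\mathcal S_d$ in (R2), we obtain
$$\dim I\mathcal S_j\le\dim R_{j+3d}+3d\qquad\text{for all }j. \tag{8}$$

Let $Z'$ be the support of a nonzero element of $R_l$, where $d\le l\le k$. Refine $Y$ by this element. Lemma 11 gives $|Z'|>K^{1-\varepsilon}$. Applying (R1) and the argument for (8) to the refined weight gives
$$\dim R_j|_{Z'}\ge j-O(l)\qquad\text{for }j\le k. \tag{9}$$

*Step 2: Long runs.* By (1), on the line of a run $\zeta$ the weight is a polynomial $h_\zeta(t)$ of degree at most $d$, with coefficients in $R_d$. Let $s$ be the first time of $\zeta$. Let $e$ be the first element of $s+P\mathbb Z$ after the last time of $\zeta$ with $h_\zeta(e)\ne0$. It exceeds that last time by at most $(d+1)P$. The times of $\zeta$ are exactly the $z\in s+P\mathbb Z$ with $s\le z<e$ and $h_\zeta(z)\ne0$. Call $\zeta$ *long* if $e-s>kP$.

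We will repeatedly use the following fact.

> $(*)$ Let $\alpha\ne0$ be a function on $Z$. On its support, let $\xi(\zeta)\in\{s,e,(s+e)/2\}$. If $\alpha\xi^j\in R_{O(k)}$ for $0\le j\le4k$, then the support of $\alpha$ contains a long run.

Otherwise, $t-\xi$ takes at most $4k+1$ values on the points of these runs. Refining by $\alpha\,r(t-\xi)$, for a suitable polynomial $r$, keeps a single value. This leaves at most one point per run at cost $O(k)$, contrary to our assumption.

*Step 3: Admissible families.* Consider families $\nu=(\nu_\zeta)_{\zeta\in Z}$ of finitely supported functions on $\mathbb Z$. Call $\nu$ *admissible* if its $j$-th moment $\zeta\mapsto\sum_z\nu_\zeta(z)z^j$ lies in $R_{O(i+j)}$ for all $j=O(k)$. Linear combinations of translates of $\nu$ are then admissible with the same constants. Admissibility is also preserved by multiplication with a polynomial in $z$ of degree $O(i)$ with coefficients in $R_{O(i)}$. We use this last operation a bounded number of times.

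By (8), Lemma 6 applies to $B_j=R_j$ and $M_j=\{If/I1\mid f\in\mathcal S_j\}$, with parameters $3d$, $i$, and $k\sqrt{\log K}$. By (6) and (7), the bound in (3) is $o(i)$. By (9), $\dim R_i\ge i-O(d)$. So the denominator $w$ is nonzero. The family with values $w(\zeta)h_\zeta(z)/I1(\zeta)$ at the times of $\zeta$, and zero elsewhere, is therefore admissible and nonzero.

Apply $\nabla^{d+1}$ to it and call the result $\nu^0$. The function $\nu^0_\zeta$ is supported in $\{s,e\}+\{0,P,\dots,dP\}$. If $w(\zeta)\ne0$, it is nonzero at $s$, and it is nonzero at $e$ provided that $e>s+dP$.

*Step 4: Shrinking supports.* Let $\nu\ne0$ be admissible. Suppose that there are sets $X_\zeta$ with at most two elements such that
$$X_\zeta\subseteq\operatorname{supp}\nu_\zeta\subseteq X_\zeta+\{0,P,\dots,2dP\}.$$
We claim that some nonzero admissible family is supported in the sets $X_\zeta$.

The set $Z'=\{\zeta\mid\nu_\zeta\ne0\}$ is the support of a generic combination of the first $4d+2$ moments. By (9), some $i'$ with $i\le i'=O(i)$ satisfies $\dim R_{i'}|_{Z'}\ge i$. So the polynomials $\psi(z)$ of degree at most $i$ with coefficients in $R_{i'}|_{Z'}$ form a space of dimension at least $i^2$.

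Let $\nu^*$ be a generic combination of the translates of $\nu$ by $0,P,\dots,2dP$. Its supports have at most $8d+2$ elements. Require the first $8d+2$ moments of $\psi\nu^*$ to vanish. Each of these moments lies in $R_{O(i)}$, so by (7) we impose only $O(dN/k)=o(i^2)$ linear conditions. Hence there is a solution $\psi\ne0$. It satisfies $\psi\nu^*=0$, so $\psi_\zeta$ vanishes on $X_\zeta+\{0,P,\dots,2dP\}$.

Choose $l\ge1$ minimal such that $\psi_\zeta(z-lP)\ne0$ for some $\zeta\in Z'$ and $z\in X_\zeta$. Then $\psi(\cdot-lP)\,\nu$ is nonzero, admissible, and supported in the sets $X_\zeta$. This proves the claim.

*Step 5: Both ends.* Write $\delta_z$ for the indicator function of $z$. Step 4, applied to $\nu^0$, gives a nonzero admissible family supported in $\{s,e\}$. We want one which is nonzero at both ends of some run.

If this is not yet the case, the family has the form $\alpha\delta_\xi$ with $\xi(\zeta)\in\{s,e\}$. Then $\alpha\xi^j\in R_{O(i+j)}$, so
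$$\nu'=\alpha\prod_{l=0}^{d}(z-\xi-lP)\cdot\nu^0$$
is admissible. It is nonzero by $(*)$. Let $\xi'$ be the least element of the support of $\nu'_\zeta$, where this is nonempty. That support lies in $\xi'+\{0,P,\dots,dP\}$. Moreover, $\xi'$ is the end other than $\xi$, unless $\xi'-\xi\in\{P,\dots,2dP\}$.

Step 4 gives a nonzero admissible family $\beta\delta_{\xi'}$. Multiplying it by $\alpha\prod_{l=1}^{2d}(z-\xi-lP)$ removes the exceptions. The product is still nonzero, since the support of $\alpha\beta$ contains a long run by $(*)$. Now add $\alpha\delta_\xi$.

In either case, after renaming, we have an admissible family $\alpha\delta_s+\beta\delta_e$ with $\alpha\beta\ne0$. Its moments $\mu_j$ satisfy
$$\mu_j\mu_{l+1}-\mu_{j+1}\mu_l=w_1\,\frac{s^je^l-s^le^j}{e-s},\qquad\text{where }w_1=\alpha\beta(e-s)^2.$$
These fractions span the symmetric polynomials in $s$ and $e$. Hence
$$w_1r(s,e)\in R_{O(i+j)}\quad\text{for all symmetric }r\text{ of degree }j=O(k). \tag{10}$$

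*Step 6: Matching.* Let $w_2=w_1\prod_{l=1}^{2d+2}(g^2-l^2P^2)\in R_{O(i)}$. By $(*)$ with $\xi=c/2$, we have $w_2\ne0$. We apply Proposition 10 on the support of $w_2$, with a sufficiently large constant multiple $i'$ of $i$.

On this support $g>2(d+1)P$, so $[s,c/2)$ lies in the time span of its run. This is (M1). The statistics $i'!\,P^{i'}\binom\cdot v^u$ with $|v|\le i'$ give (M2). By (10) we have $w_2A_k\subseteq R_{O(k)}$, so (7) gives (M3).

For (M4), summing the polynomial $h_\zeta$ gives $I1=\Phi(e)-\Phi(s)$, where $\Phi$ has degree at most $d+1$ and coefficients in $R_d$. So $I1=g\chi$ with a positive $\chi\in A_d$. Put $\omega=\chi w_2$. For $f\in A_k$, the function $w_2f$ is induced by a statistic of degree $O(k)$. Hence $\lambda(g\omega f)=\Lambda(h\,w_2f)=0$.

Let $\pi$ be the resulting polynomial. By $(*)$, the support of $w_2\pi$ contains a long run. So the alternative $g\le k$ fails, and all runs in this support have twins. By (1), every statistic in $\mathcal S_{i'}$ is given by the same polynomial in $t$ on the lines of two twins. So twins have the same times, the same weights, and $i'$-binomially equivalent points. They also agree in $w_2\pi$. Refining $Y$ by $w_2\pi$ therefore contradicts Lemma 4(2). ∎

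## 7 Return words

For a point $p$ of a selection $Y$, let $\sigma(p)$ be the next point of $Y$ in the same word, or the whole word if there is none. The *return word* of $p$ is $\rho(p)=p^{-1}\sigma(p)$. Throughout this section, $k_*=K^{0.99}$. We first arrange that no short return word is frequent.

**Lemma 13.** *Let $Y$ be a selection of cost $k_*$ with at most $K^{1.211}$ points. Then there is a selection $Y'$ of cost $O(k_*)$ in which every word of length at most $K$ is the return word of at most $k_*+1$ points.*

*Proof.* Let $j=K^{0.76}$. Among the zero sets in $Y$ of statistics in $\mathcal S_j$ which have at least $k_*$ points, choose a minimal one $C$. By Lemma 4(1), $Y$ itself is a candidate. Polynomials in $t$ show that $\dim\mathcal S_{k_*}|_C\ge k_*/2>j|Y|/k_*$. By Lemma 7, $C$ contains a selection $Y'$ of cost $O(k_*)$.

The intersection of two zero sets is the zero set of a generic linear combination. By minimality, every $f\in\mathcal S_j$ vanishing at $k_*$ points of $Y'$ therefore vanishes on $Y'$. In particular, $\dim\mathcal S_j|_{Y'}\le k_*$.

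Suppose that $v$, with $|v|\le K$, is the return word in $Y'$ of $k_*+2$ points. Then $pv\in Y'$ for at least $k_*$ points $p\in Y'$. So if $f\in\mathcal S_j$ vanishes on $Y'$, then so does $f(\cdot\,v)$, and by induction so does every $f(\cdot\,v^l)$. Write $v$ as a power of a primitive word $u$. By (S2), $f$ vanishes on the $u$-lines through $Y'$. Counting dimensions as for (7), the $u$-invariant statistics of degree at most $j/2$ span a space of dimension at most $2k_*/j=2K^{0.23}$ on $Y'$.

Take $\tau$ of degree at most $K^{0.52}$ from Lemma 2. Its first $K^{0.24}/2$ powers lie in this space, so $\tau$ takes at most $2K^{0.23}$ values on $Y'$. Refine by a polynomial in $\tau$ to keep one value. Now the factor between consecutive points is a power of $u$ or has length $\Omega(K^{1.04})$. The latter happens $O(K^{0.97})$ times.

Using a polynomial in $t$, remove the points preceding these long factors and the last point in each word. By Lemma 4(1), some points remain. They form a $u$-spaced selection of cost $O(k_*)$ with $O(K^{0.97})$ runs. This contradicts Lemma 11. ∎

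**Proposition 14.** *Every selection of cost $k_*$ has more than $K^{1.211}$ points.*

*Proof.* Suppose not. Let $Y$ be the selection provided by Lemma 13, with weight $h\in\mathcal S_d$ and $d=O(k_*)$. Put $k=K^{1-\varepsilon}$. On $Y$, consider
$$R_j=\mathcal S_j|_Y,\qquad M_j=\{f\circ\sigma\mid f\in\mathcal S_j\},\qquad B_j=R_j\cap M_j.$$
On $Y$ we have $J(hf)\circ\sigma=J(hf)+hf$. This function lists the partial sums of $hf$, so it determines $f|_Y$. Hence
$$\dim B_{j+d+1}\ge\dim R_j\ge\dim M_j-2, \tag{11}$$
and Lemma 6 applies with $d+1$.

We first show that
$$\dim R_j=O(N/k)\qquad\text{for all }j=O(k). \tag{12}$$
Let $j=\Theta(k\log K)$ and apply Lemma 6 with both of its parameters $i,k$ equal to $j$. Let $Y_1$ be the support of the denominator $w$. It is empty or a selection of cost $O(j)$. By (S3), $w\cdot(f\circ\rho)\in R_{9j}$ for all $f\in\mathcal S_j$.

In particular, $C=\{p\in Y_1\mid|\rho(p)|\le j\}$ is the zero set in $Y_1$ of a statistic in $\mathcal S_{9j}$. For a word $v$ with $|v|\le j$, the statistic
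$$f_v=\binom\cdot v\prod_{|v|<l\le j}(t-l)\in\mathcal S_j$$
is nonzero at $v$ and at no other word of length at most $j$. So $w\cdot(f_v\circ\rho)$ picks out the points of $C$ with return word $v$. There are at most $k_*+1$ of them, and polynomials in $t$ isolate their times. Hence $\dim\mathcal S_{10j}|_C\ge|C|/2$.

On the other hand, $C$ contains no selection of cost $o(K)$. We could refine such a selection to a single value of $\rho$, contradicting Lemma 4(1). Lemma 7, applied at degree $k\log^2K$, therefore gives $|C|=O(|Y_1|/\log K)$. At most $2N/j$ points have return words longer than $j$. So $|Y_1|=O(N/k)$. Together with (3), this gives
$$\dim B_j\le\dim B_j|_{Y\setminus Y_1}+|Y_1|\le K^{-\varepsilon}\dim B_{8j}+O(N/k).$$
Remark 1 and (11) now yield (12).

Next, put $i=K^{0.996}$. Then $dN/k=o(i^2)$ and $i(N/k^2)^2=kK^{-\varepsilon}$. Apply Lemma 6 with parameters $d+1$, $i$, and $3k$. By (12), the bound in (3) is $o(i)$. By (11) and Lemma 4(1), $\dim B_i\ge i-d$. So the new denominator $w\in R_{2i}$ is nonzero.

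We apply Proposition 10 on the support of $w$, with $3i$ in place of $i$, and with $s=t$ and $e=t\circ\sigma$. Condition (M1) is immediate, and the binomial coefficients give (M2). Since $e^l\in M_l$, both $wA_k$ and $wgA_k$ lie in $R_{O(k)}$. So (12) gives (M3), and (2) gives (M4) with $\omega=hw$.

Refine $Y$ by $w\pi$, where $\pi$ is the resulting polynomial. If $g\le k$ on its support, we can refine further to a single value of $\rho$, as above. This contradicts Lemma 4(1). Otherwise every remaining point has a twin. Twins have the same time, are $3i$-binomially equivalent, and agree in $h$, $w$, and $\pi$. This contradicts Lemma 4(2). ∎

Combining the three phases gives the main result.

**Theorem 15.** *For all sufficiently large $k$, any two distinct words $x\equiv_ky$ have length greater than $k^{2.0005}$. Consequently, over every alphabet, a word of length $n$ is determined by the numbers of occurrences of its subwords of length $O(n^{0.4999})$.*

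*Proof.* If the first statement fails, we are in the setting of Section 3. Proposition 8 gives a selection of cost $K^{0.8}$ whose points are followed by a common word $v$ of length $L=K^{0.79}$. Let $P$ be the least period of $v$, and let $u$ be the prefix of $v$ of length $P$. Then $u$ is primitive.

If two points of the selection in the same word have distance less than $L$, then this distance is a period of $v$. So the selection is $u$-spaced. If the distance is at most $L/2$, it is a multiple of $P$, and the two points lie in the same run. Hence there are $O(N/L)=O(K^{1.2105})$ runs.

Proposition 12 now gives a selection of cost $K^{0.99}$ with $O(K^{1.2105})$ points. This contradicts Proposition 14. The second statement follows since $1/2.0005<0.4999$. ∎

## 8 Summary and Outlook

We studied the counting version of Simon's congruence and showed that it separates all words of length $n$ at some $k=O(n^{0.4999})$. Thus $1/2$ is not the correct exponent in the $k$-deck problem. Common denominators make factors, ends of runs, and gaps accessible to subword counts, and the gaps then allow a sharper Chebyshev estimate than the positions do.

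The distance to the lower bound $\exp(\Omega(\sqrt{\log n}))$ remains large, and we do not know whether $\theta(n)=n^{o(1)}$. Our parameters can be improved somewhat, but Proposition 10 requires $n$ to be close to $K^2$. A substantially smaller exponent would need a way to repeat the thinning of Phase 2 for selections with many more points.
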